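# Sharp Estimates for Calderón–Coifman–Journé Commutators and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the functions $F$ for which the $n$-parameter singular integrals of Calderón–Coifman–Journé type are bounded for all bounded real symbols: $F$ must have $n$ derivatives locally in $L^2$. We also show that the commutator of order $k$ grows exactly like $k^{n/2}$, and that for a real symbol in two parameters the growth exponent is $1/4$. As an application we find the sharp bound for the Cauchy integral on polydiscs.

## 1. Introduction

The commutators of Calderón [2] are the basic multilinear multiplier operators with symbols of limited smoothness. They have the following $n$-parameter versions. For $x,y\in\mathbb R^n$, let $R(x,y)$ be the axis-parallel rectangle with opposite corners $x$ and $y$, and let $\langle a\rangle_R$ be the mean of $a$ over $R$. The Calderón–Coifman–Journé commutator of order $k$ is
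$$
\mathcal C_k^{(n)}(f;a_1,\dots,a_k)(x)=\mathrm{p.v.}\int_{\mathbb R^n}\prod_{j=1}^k\langle a_j\rangle_{R(x,y)}\,\frac{f(y)\,dy}{\prod_{i=1}^n(x_i-y_i)}. \tag{1.1}
$$
These operators arise as the Taylor coefficients of
$$
T_{F,a}f(x)=\mathrm{p.v.}\int_{\mathbb R^n}F\big(\langle a\rangle_{R(x,y)}\big)\frac{f(y)\,dy}{\prod_{i=1}^n(x_i-y_i)}. \tag{1.2}
$$
For $n=1$, real $a$, and $F(t)=1/(1+\mathrm it)$, this is the Cauchy integral on a Lipschitz graph.

When $n=1$, Coifman, McIntosh, and Meyer [7] bounded the $L^2$ norm of (1.1) by $Ck^4\prod\|a_j\|_\infty$. Christ and Journé [5] lowered the exponent to $1+\eta$, for any $\eta>0$. Coifman, David, and Meyer [6] treated (1.2) for smooth $F$. For real $a$ with $\|a\|_\infty\le M$, Murai [16] obtained the bound $C(1+M)$ for $F(t)=e^{\mathrm it}$ and the bound $C(1+M)^{1/2}$ for the Cauchy integral. David [8] showed that the latter is sharp. By Fourier inversion, the former covers all $F$ with more than $3/2$ derivatives in $L^2$. Recently Hernández, Mateu, and Prat [13] proved that, for a single real symbol with $\|a\|_\infty\le1$, the commutators are bounded uniformly in $k$.

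The case $n\ge2$ was proposed by Coifman. Journé treated analytic $F$ with $\|a\|_\infty$ small [14], and proved polynomial growth in $k$ for $n=2$ [15]. Muscalu [17] proved polynomial growth for every $n$. It follows that (1.2) is bounded when $F$ is analytic in a disc of radius larger than $\|a\|_\infty$. Grafakos, He, Nguyen, and Yan [11] derived the case $k=1$, in the full open range of Lebesgue exponents, from a multiparameter multiplier theorem with Sobolev conditions.

These results leave open how smooth $F$ has to be and how fast the commutators really grow. Our first theorem answers the first question. To our knowledge it is new even for $n=1$. For fixed $1<p<\infty$ put
$$
\mathcal N_F(M)=\sup\big\{\|T_{F,a}\|_{L^p\to L^p}:\ a \text{ real},\ \|a\|_\infty\le M\big\}.
$$

**Theorem 1.1.** *Let $n\ge1$, $1<p<\infty$, and let $F:\mathbb R\to\mathbb C$ be continuous. Then $T_{F,a}$ is bounded on $L^p(\mathbb R^n)$ for every real $a\in L^\infty(\mathbb R^n)$ if and only if the distributional derivative $F^{(n)}$ lies in $L^2_{\rm loc}(\mathbb R)$. Moreover, for all $M>0$,*
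$$
\begin{aligned}
\mathcal N_F(M)&\lesssim \|F\|_{L^\infty(-M,M)}+M^{n-\frac12}\|F^{(n)}\|_{L^2(-M,M)},\\
\mathcal N_F(M)&\gtrsim \|F\|_{L^\infty(-M,M)}+M^{n-\frac12}\|F^{(n)}\|_{L^2(-M/2,M/2)}.
\end{aligned}\tag{1.3}
$$

The theorems of Murai and David therefore take the following form on polydiscs.

**Corollary 1.2.** *Let $M\ge1$. For $F(t)=1/(1+\mathrm it)$ we have $\mathcal N_F(M)\approx M^{n-1/2}$. For $F(t)=e^{\mathrm it}$ we have $\mathcal N_F(M)\approx M^n$.*

We next give the exact growth of (1.1) for complex symbols.

**Theorem 1.3.** *Let $n\ge2$ and $1<p<\infty$. For all $k\ge1$,*
$$
\|\mathcal C_k^{(n)}(f;a_1,\dots,a_k)\|_{L^p}\lesssim k^{n/2}\,\|f\|_{L^p}\prod_{j=1}^k\|a_j\|_{\infty}.
$$
*The factor $k^{n/2}$ is optimal, even when $a_1=\dots=a_k$.*

For a single real symbol the answer is not the one suggested by tensor products. The uniform bound of [13] fails in two parameters, and a new exponent appears.

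**Theorem 1.4.** *Let $1<p<\infty$, and let $\mathcal R_k^{(n)}$ be the supremum of the $L^p$ norms of $\mathcal C^{(n)}_k(\,\cdot\,;a,\dots,a)$ over real $a$ with $\|a\|_\infty\le1$. Then for every $\eta>0$,*
$$
k^{1/4}\lesssim \mathcal R_k^{(2)}\lesssim_\eta k^{1/4+\eta}.
$$
*For every $n\geq 2$ we have $\mathcal R_k^{(n)}\gtrsim k^{\lfloor n/2\rfloor/4}$.*

We do not know whether $\eta$ can be removed, and we do not determine the real exponent for $n\ge3$.

For the upper bounds we use Figiel's decomposition [10] to reduce matters to Carleson estimates for mixed differences of $F(\langle a\rangle_R)$. We prove these with convexity arguments in the spirit of the Bellman function method [18], together with a Solyanik estimate of Hagelstein and Parissis [12]. For the lower bounds we place martingales at widely separated scales, a device familiar from Bourgain [1]. The example behind $k^{1/4}$ is a branching version of Carleson's counterexample [3], as presented by Tao [19].

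Intervals are bounded and open, and rectangles are products of intervals. A step function is a finite linear combination of indicators of dyadic cubes. Principal values are taken weakly on step functions, as explained in Section 2.2. Unless stated otherwise, implicit constants depend only on $n$, $p$, and fixed exponents.

## 2. Preliminaries

### 2.1. Carleson estimates

We work in $\mathbb R^d$ with $1\le d\le n$. By the strong maximal theorem, if $U$ is a union of rectangles satisfying $|R\cap E|\ge c|R|$, then
$$
|U|\lesssim_c|U\cap E|. \tag{2.1}
$$

On intervals $J=(u,v)$ we use the measure $dJ=du\,dv/(v-u)$, and on rectangles the product measure $dR$. For $B\subset\{1,\dots,d\}$ write $R=R_B\times R_{B^c}$. For a function $\Phi\ge0$ on rectangles put
$$
\mathcal A_B\Phi(z)=\int_{R_B\ni z_B}\ \sup_{R_{B^c}\ni z_{B^c}}\Phi(R)\,\frac{dR_B}{|R_B|},\qquad
[\Phi]_B=\sup_\Omega\frac1{|\Omega|}\int\mathcal A_B(\Phi\,1_{R\subset\Omega})\,dz,
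$$
where $\Omega$ runs over bounded open sets. These quantities are subadditive in $\Phi$. When $B=\{1,\dots,d\}$ we obtain the product Carleson norm
$$
[\Phi]=\sup_\Omega|\Omega|^{-1}\int_{R\subset\Omega}\Phi\,dR .
$$

**Lemma 2.1.** *(i) If $B$ is the disjoint union of $B_1,\dots,B_r$, then $[\Phi_1\cdots\Phi_r]_B\lesssim\prod_j[\Phi_j]_{B_j}$.*

*(ii) Suppose that $\Phi_1$ has one-dimensional Carleson norm at most $A$ in the $i$th side, whenever the other sides are fixed. Then $[\Phi_1\Phi_2]\le A[\Phi_2]_{\{i\}^c}$.*

*Proof.* (i) Assume $[\Phi_j]_{B_j}\le1$ and fix $\Omega$. Let $E$ be the set where $\mathcal A_{B_j}(\Phi_j1_{R\subset\Omega})>t$ for some $j$. Let $\Omega_1$ be the union of the rectangles $R\subset\Omega$ with $|R\cap E|>|R|/2$. By Chebyshev's inequality and (2.1), $|\Omega_1|\le|\Omega|/2$ if $t$ is a large constant.

Let $\Phi$ be the restriction of $\prod\Phi_j$ to the rectangles contained in $\Omega$ but not in $\Omega_1$. For fixed $R_B$, each level set of $1_{R_B}(z_B)\sup_{R_{B^c}\ni z_{B^c}}\Phi(R)$ is a union of rectangles having at least half their measure outside $E$. Also $\mathcal A_B\Phi\le\prod_j\mathcal A_{B_j}(\Phi_j1_{R\subset\Omega})$ pointwise. Hence (2.1) gives
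$$
\int\mathcal A_B\Phi\lesssim\int_{\Omega\setminus E}\mathcal A_B\Phi\le t^r|\Omega|.
$$
Repeat the argument with $\Omega_1$ in place of $\Omega$, and so on. The measures decrease geometrically, so every rectangle is eventually counted and the bounds can be summed.

(ii) Fix the other sides, and let $W_s$ be the union of the intervals $J$ for which $\Phi_21_{R\subset\Omega}>s$. Then
$$
\int\Phi_1\Phi_21_{R\subset\Omega}\,dJ\le A\int_0^\infty|W_s|\,ds=A\int\sup_{J\ni z_i}\big(\Phi_21_{R\subset\Omega}\big)\,dz_i .
$$
Now integrate over the other sides. ∎

The next lemma is a form of the Solyanik estimate in [12].

**Lemma 2.2.** *Let $b\ge0$, and let $U$ be a bounded union of rectangles with $\langle b\rangle_R\le\alpha$. Then $|U\cap\{b>t\}|\le2d(\alpha/t)^{1/d}|U|$. Consequently,*
$$
\int_Ub^s\lesssim\alpha^s|U|\quad(0<s<1/d),\qquad \int_Ub^s\lesssim\alpha^{1/d}\|b\|_\infty^{s-1/d}|U|\quad(s>1/d).
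$$

*Proof.* We may assume that the family of rectangles is countable. Put $\rho=(\alpha/t)^{1/d}$ and $E_0=U\cap\{b>t\}$. Obtain $E_i$ from $E_{i-1}$ by deleting every segment that crosses one of the rectangles in the $i$th direction and in which $E_{i-1}$ has density at most $\rho$. A finite family of intervals has a subfamily with the same union and overlap at most two. Hence $|E_{i-1}\setminus E_i|\le2\rho|U|$.

It remains to see that $E_d$ is empty. Let $R=J_1\times\dots\times J_d$ be in the family. We claim that for $0\le i<d$,
$$
E_i\cap R\subset J_1\times\dots\times J_i\times Y_i,
$$
where $Y_i$ has density at most $\rho^{d-i}$ in $J_{i+1}\times\dots\times J_d$. For $i=0$ this is Chebyshev's inequality. For the inductive step, let $Y_i$ be the set over which the section of $Y_{i-1}$ has density greater than $\rho$ in $J_i$. Finally, $Y_{d-1}$ has density at most $\rho$ in $J_d$, so $E_d\cap R=\emptyset$. ∎

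Fix $0<\varepsilon\le1/2$ and choose an end, left or right. Split each interval $J$ into $J'$ and $J''$, where $J''$ lies at the chosen end and $|J''|=\varepsilon|J|$. For a function $\kappa$ on intervals put
$$
D\kappa(J)=\kappa(J)-\kappa(J').
$$
When the choices need to be displayed we write $D^-_\varepsilon$ for the left end and $D^+_\varepsilon$ for the right end.

**Lemma 2.3.** *Let $\Psi\ge0$ be continuous and convex on a closed convex subset of $\mathbb R^m$, and let $w$ be a bounded function on $\mathbb R$ with values in that set. Put*
$$
\Gamma(J)=(1-\varepsilon)\Psi(\langle w\rangle_{J'})+\varepsilon\Psi(\langle w\rangle_{J''})-\Psi(\langle w\rangle_J)\ge0 .
$$
*Then $\int\Gamma\,dJ\lesssim\varepsilon\log(1/\varepsilon)\int\Psi(w)\,dx$.*

*Proof.* Assume $\int\Psi(w)<\infty$. By Jensen's inequality, $\psi(t)=\int\Psi(\langle w\rangle_{(x,x+t)})\,dx$ lies between $0$ and $\int\Psi(w)$. By translation invariance,
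$$
\int\Gamma((x,x+t))\,dx=(1-\varepsilon)\big[\psi((1-\varepsilon)t)-\psi(t)\big]+\varepsilon\big[\psi(\varepsilon t)-\psi(t)\big].
$$
For $0<c<1$, the integral of $\psi(ct)-\psi(t)$ against $dt/t$ over any compact subinterval of $(0,\infty)$ telescopes. It is at most $\log(1/c)\sup\psi$. ∎

In $\mathbb R^d$ we choose a number $\varepsilon_i$ and an end in each coordinate, and let $D=D_1\cdots D_d$. For $\delta>0$ define the seminorm
$$
\|\kappa\|_\delta=\sup\,(\varepsilon_1\cdots\varepsilon_d)^{-(1+\delta)/2}\,\big[\,|D\kappa|^2\big]^{1/2},
$$
with the supremum over all these choices. It increases with $\delta$ and satisfies Minkowski's integral inequality. For $d=0$ we put $\|\kappa\|_\delta=|\kappa|$.

Let $\theta\in[0,1]^d$ and $R=\prod J_i$. Let $\mu_{R,\theta}$ be the product of the probability measures with densities
$$
\theta_i\frac{1_{J_i}}{|J_i|}+(1-\theta_i)\frac{1_{J_i'}}{|J_i'|}.
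$$
Write $\theta_B=\prod_{i\in B}\theta_i$ and $\bar\theta=\theta_1\cdots\theta_d$. On $R$, the density of $\mu_{R,\theta}$ lies between $\bar\theta/|R|$ and $2^d/|R|$. Put
$$
a^\theta(R)=\int a\,d\mu_{R,\theta},\qquad a_B^\theta=\Big(\prod_{i\in B}\partial_{\theta_i}\Big)a^\theta,\qquad a_i^\theta=a^\theta_{\{i\}}.
$$
The function $a^\theta$ is affine in each $\theta_i$. For scalar or vector valued $a$, the chain rule gives
$$
D\big(F(\langle a\rangle)\big)=\sum_\pi\int_{[0,1]^d}F^{(|\pi|)}(a^\theta)\big[a_B^\theta:B\in\pi\big]\,d\theta, \tag{2.2}
$$
where $\pi$ runs over the partitions of $\{1,\dots,d\}$.

The following estimate holds for an arbitrary weight $b\geq1$. This is what allows it to be iterated over the parameters.

**Lemma 2.4.** *Let $0\le\gamma<1$ and $\omega_B=\prod_{i\in B}\varepsilon_i^{2-\gamma}\log(1/\varepsilon_i)$. Let $b\ge1$ be bounded, and let $\phi$ be real, bounded, and of bounded support. Then*
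$$
\int\mathcal A_B\big(|\phi^\theta_B|^2(b^\theta)^{-\gamma}\big)\,dz\lesssim_\gamma\theta_B^{-\gamma}\,\omega_B\int\phi^2b^{-\gamma}.
$$

*Proof.* First let $d=1$. The Hessian of $\Psi(x,y)=x^2y^{-\gamma}$, evaluated at a vector with first component $h$, is at least $2\frac{1-\gamma}{1+\gamma}y^{-\gamma}h^2$. Take $w=(\phi,b)$ in Lemma 2.3. Since $\langle b\rangle_{J''}\le\langle b\rangle_J/\varepsilon$, Taylor's formula at $\langle w\rangle_J$ gives
$$
\Gamma(J)\gtrsim\varepsilon^{1+\gamma}\langle b\rangle_J^{-\gamma}\,|\langle\phi\rangle_{J''}-\langle\phi\rangle_J|^2 .
$$
Since $D\langle\phi\rangle(J)=\frac{\varepsilon}{1-\varepsilon}(\langle\phi\rangle_{J''}-\langle\phi\rangle_J)$, it follows that
$$
\int|D\langle\phi\rangle(J)|^2\langle b\rangle_J^{-\gamma}\,dJ\lesssim\varepsilon^{2-\gamma}\log(1/\varepsilon)\int\phi^2b^{-\gamma}. \tag{2.3}
$$

In general, fix $R_B$. Let $\tilde\phi$ be the mixed difference, in the coordinates of $B$, of the partial mean of $\phi$ over $R_B$. Let $\tilde b$ be the partial mean of $b$ over $R_B$. Both are functions of $z_{B^c}$. With $\mu=\mu_{R_{B^c},\theta}$ we have $\phi_B^\theta=\int\tilde\phi\,d\mu$ and $b^\theta\ge\theta_B\int\tilde b\,d\mu$. For $r=2-\gamma>1$, Hölder's inequality gives
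$$
\Big|\int\tilde\phi\,d\mu\Big|^2\Big(\int\tilde b\,d\mu\Big)^{-\gamma}\le\Big(\int(\tilde\phi^2\tilde b^{-\gamma})^{1/r}d\mu\Big)^r.
$$
The strong maximal operator is bounded on $L^r$. So the left side in the lemma is at most $C\theta_B^{-\gamma}\iint\tilde\phi^2\tilde b^{-\gamma}\,dz_{B^c}\,dR_B$. Now apply (2.3) in each coordinate of $B$ in turn. ∎

Taking $\gamma=0$ and $\phi=a1_\Omega$, we obtain
$$
\big[\,|a_B^\theta|^2\big]_B\lesssim\|a\|_\infty^2\prod_{i\in B}\varepsilon_i^2\log(1/\varepsilon_i). \tag{2.4}
$$
Together with (2.2) and Lemma 2.1(i), this yields a crude estimate. Suppose that $a$ takes values in a compact convex set $\mathcal K\subset[-1,1]^m$, and that the partial derivatives of $G$ of order at most $d$ are continuous and bounded by $1$ on $\mathcal K$. Then
$$
\|G(\langle a\rangle)\|_{1/2}\lesssim m^d. \tag{2.5}
$$

### 2.2. A boundedness criterion

For step functions $\varphi,\psi$ on $\mathbb R$, define a measure on intervals $J=(u,v)$ by
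$$
m(\varphi,\psi)=\big(\varphi(u)\psi(v)-\varphi(v)\psi(u)\big)\,dJ .
$$
Its total variation $\|m(\varphi,\psi)\|$ is finite, because the density vanishes unless $J$ contains a jump. Hence, for every bounded measurable function $\kappa$ on rectangles, the form
$$
\Lambda_\kappa(f,g)=\lim_{s\to0}\iint_{\min_i|x_i-y_i|>s}\frac{\kappa(R(x,y))f(y)g(x)}{\prod_i(x_i-y_i)}\,dy\,dx
$$
exists on step functions, and
$$
\Lambda_\kappa(\otimes\varphi_i,\otimes\psi_i)=\int\kappa\,d\big(\otimes_i\, m(\varphi_i,\psi_i)\big).
$$
This defines (1.1) and (1.2). Since $\Lambda_\kappa(g,f)=(-1)^n\Lambda_\kappa(f,g)$, duality and interpolation show that the norm on $L^p$ dominates the norm on $L^2$. It therefore suffices to prove lower bounds for $p=2$.

For $S\subset\{1,\dots,n\}$ and a rectangle $Q\subset\mathbb R^{S^c}$, write $\kappa_Q(P)=\kappa(P\times Q)$, where $P$ is a rectangle in $\mathbb R^S$.

**Proposition 2.5.** *Let $0<\delta\le1$. Suppose that for every $S\subset\{1,\dots,n\}$, including the empty and the full set, and for all rectangles $Q'\subset Q\subset\mathbb R^{S^c}$,*
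$$
\text{(a)}\quad\|\kappa_Q\|_\delta\le A,\qquad\qquad\text{(b)}\quad\|\kappa_Q-\kappa_{Q'}\|_\delta\le A\big(|Q\setminus Q'|/|Q|\big)^\delta .
$$
*Then $|\Lambda_\kappa(f,g)|\lesssim A\|f\|_p\|g\|_{p'}$ for $1<p<\infty$. When $n=1$, condition (a) for $S=\{1\}$ may be replaced by $[\,|D_\varepsilon^\pm\kappa|^2]\le A^2\varepsilon^\delta$.*

Condition (b) is vacuous when $S$ is the full set.

*Proof.* **Step 1: decomposition.** For a dyadic interval $I$, let $h_I$ equal $1$ on its left half and $-1$ on its right half. Put $\hat\varphi(I)=|I|^{-1}\int\varphi h_I$ and $I_l=I+l|I|$.

We may assume that $f,g$ are finite combinations of tensor products of Haar functions. Indeed, let $E_j$ average over dyadic intervals of length $2^j$. For a step function $\varphi$, the finite Haar sum $\varphi-E_j\varphi$ tends to $\varphi$ in $L^p$ as $j\to\infty$. Making this replacement for $\varphi$ and $\psi$ changes $m(\varphi,\psi)$ by $O(j2^{-j})$ in total variation.

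For finite Haar sums, telescope $m(E_j\varphi,E_j\psi)$ in $j$. For all large $L$ this gives
$$
\begin{aligned}
m(\varphi,\psi)={}&\sum_I\sum_{|l|\le L}\hat\varphi(I_l)\hat\psi(I)\,m(h_{I_l},h_I)\\
&+\sum_I\sum_{|l|\le L}\Big[(\langle\varphi\rangle_{I_l}-\langle\varphi\rangle_I)\hat\psi(I)-\hat\varphi(I)(\langle\psi\rangle_{I_l}-\langle\psi\rangle_I)\Big]m(1_{I_l},h_I)\\
&+\sum_I\Big[\langle\varphi\rangle_I\hat\psi(I)-\hat\varphi(I)\langle\psi\rangle_I\Big]m(1_{(2L+1)I},h_I).
\end{aligned}
$$
The first two lines contain three *shift* terms, and the last contains two *paraproduct* terms. The shift measures have total variation $O(|I|/(1+|l|))$. The last measure differs by $O(|I|/L)$ from $|I|\beta_I$, where
$$
\beta_I=|I|^{-1}\big(h_I(v)-h_I(u)\big)1_{|J|<L|I|}\,dJ .
$$

Apply this identity in each coordinate. Only finitely many $I$ occur, independently of $L$. So we may use $\beta_I$ throughout, with an error $O_{f,g}(AL^{-1}\log^nL)$. The estimates below are uniform in $L$. We are left with $5^n$ expressions
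$$
\sum_l\sum_R|R|\,c_{R,l}\,f_{R,l}\,g_{R,l}. \tag{2.6}
$$
Here $R$ is dyadic, $S$ is the set of paraproduct coordinates, and $l=(l_i)_{i\notin S}$. The numbers $f_{R,l}$ and $g_{R,l}$ are the corresponding coefficients of $f$ and $g$. The number $c_{R,l}$ is the integral of $\kappa$ against the measures $\beta_{I_i}$ for $i\in S$, and against the shift measures divided by $|I_i|$ for $i\notin S$.

**Step 2: paraproduct coefficients.** We show that for any bounded function $\kappa$ on rectangles of $\mathbb R^d$,
$$
\sum_{\substack{P=\prod I_i\subset\Omega\\ P\text{ dyadic}}}|P|\,\Big|\int\kappa\,d(\otimes_i\beta_{I_i})\Big|^2\lesssim\|\kappa\|_\delta^2\,|\Omega|. \tag{2.7}
$$

First take $d=1$, $I=(0,1)$, and $h=h_I$. Let $Y_z(t)$ be the mean of $\kappa$ over the intervals of length $t$ containing $z$. Put $Y=Y_0-2Y_{1/2}+Y_1$. Then
$$
\int\kappa\,d\beta_I=\int_0^LY(t)\,dt=2\int_0^1\big(Y(t)-Y(2t)\big)dt+\int_1^L(1+1_{t<2})Y(t)\,dt. \tag{2.8}
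$$
If $J$ is uniformly distributed among the intervals of length $2t$ containing $z$, then its half containing $z$ is uniformly distributed among those of length $t$. Thus the first term on the right of (2.8) is an integral of the differences $D^\pm_{1/2}\kappa(J)$ against $dJ$ with bounded density. The density is supported where $|J|\le2$ and $J$ contains $0$, $1/2$, or $1$.

For the second term, write $tY(t)$ as
$$
2\int_0^{1/2}\!\!\int_{1/2}^1\Big\{[\kappa(x-t,x)-\kappa(x'-t,x')]-[\kappa(x,x+t)-\kappa(x',x'+t)]\Big\}dx'dx .
$$
Each square bracket equals $D^-_\varepsilon\kappa(J)-D^+_\varepsilon\kappa(J)$. Here $J$ is the union of the two intervals in the bracket, and $\varepsilon=(x'-x)/|J|\le1/2$. The interval $J$ has an endpoint in $I$. Also $t\le|J|\le2t$ and $dx\,dx'\,dt=|J|^2\,dJ\,d\varepsilon$.

Let $\sigma$ be the sum of $d\varepsilon/\varepsilon$ on $(0,1/2)$ and the unit mass at $1/2$. After rescaling, we have for every dyadic $I$
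$$
\int\kappa\,d\beta_I=\frac1{|I|}\sum_\pm\iint K^\pm_{I,\varepsilon}(J)\,D^\pm_\varepsilon\kappa(J)\,dJ\,d\sigma(\varepsilon),\qquad |K^\pm_{I,\varepsilon}|\lesssim w_{I,\varepsilon}. \tag{2.9}
$$
The weights are as follows.

- $w_{I,1/2}$ is the indicator of the intervals $J$ with $|J|\le2|I|$ that contain an endpoint or the midpoint of $I$.
- For $\varepsilon<1/2$, $w_{I,\varepsilon}(J)=\varepsilon|J|/|I|$ if this ratio is at most $1$ and $J$ has an endpoint in $I$. Otherwise it is zero.

In both cases the support lies in $\{J\subset3\varepsilon^{-1}I\}$. With $q=(|J|/|I|)^{1/2}$ in the first case and $q=1$ in the second,
$$
\int w_{I,\varepsilon}\,q^{-1}dJ\lesssim|I|,\qquad\sum_Iw_{I,\varepsilon}\,q\lesssim1 .
$$
By the Cauchy–Schwarz inequality, the map $\Phi\mapsto(|I|^{-1/2}\int w_{I,\varepsilon}\Phi\,dJ)_I$ is bounded from $L^2(dJ)$ to $\ell^2$, uniformly in $\varepsilon$. So are its tensor products.

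Dilate each $P\subset\Omega$ by the factors $3/\varepsilon_i$. Doing this one coordinate at a time shows that the union of the dilates has measure at most $3^d|\Omega|/\prod\varepsilon_i$. By (2.9) and Minkowski's inequality, the square root of the left side of (2.7) is at most
$$
C\|\kappa\|_\delta|\Omega|^{1/2}\int\prod_i\varepsilon_i^{\delta/2}\,d\sigma^{\otimes d}.
$$
This proves (2.7).

When $n=1$, the alternative hypothesis also gives (2.7), with $A$ in place of $\|\kappa\|_\delta$. It suffices to let $\Omega$ be a dyadic interval $I_0$. Fix $\varepsilon$. The intervals with $|I|\le\varepsilon|I_0|$ involve only $J\subset5I_0$, and contribute $O(A^2\varepsilon^\delta|I_0|)$. There are $O(\log(1/\varepsilon))$ other generations. Each contributes $O(A^2\varepsilon^{2\delta}|I_0|)$, since $|D_\varepsilon^\pm\kappa|\le A\varepsilon^\delta$ by (b). The square roots of these bounds are integrable against $\sigma$.

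**Step 3: shift coefficients.** Fix the sides $I_i$ with $i\notin S$. Let $\nu$ be the product of the corresponding shift measures, each divided by $|I_i|$. If $|l_i|\ge2$, the $i$th factor acts on a function $G$ of the $i$th side by
$$
\frac1{|I_i|}\int_{(I_i)_{l_i}}\varphi(y)\int_{I_i}h_{I_i}(x)\frac{G(R(x,y))}{x-y}\,dx\,dy,\qquad|\varphi|\le1 .
$$
In a coordinate where $|l_i|$ is largest, pair $x$ with $x+|I_i|/2$ and use (a) and (b). In the other coordinates use the total variation. This gives
$$
\Big\|\int\kappa_Q\,d\nu(Q)\Big\|_\delta\lesssim A_l:=A\prod_{i\notin S}(1+|l_i|)^{-1-\delta/n}.
$$
By (2.7), for every dyadic $Q\subset\mathbb R^{S^c}$,
$$
\sum_{P\subset\Omega}|P|\,|c_{P\times Q,l}|^2\lesssim A_l^2|\Omega| .
$$

**Step 4: summation.** For any finite sequence $(e_P)$, the last estimate implies
$$
\sum_P|P|\,|c_{P\times Q,l}|\,|e_P|\lesssim A_l\int s,\qquad s=\Big(\sum_P|e_P|^21_P\Big)^{1/2}.
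$$
This is the duality argument of [4]. Group the $P$ according to the largest $j$ with $|P\cap\{s>2^j\}|>|P|/2$. By (2.1), the union $U_j$ of a group has measure $\lesssim|\{s>2^j\}|$. The sum of $|P||e_P|^2$ over the group is $\lesssim4^j|U_j|$. Now apply Cauchy–Schwarz in each group and sum over $j$.

Take $e_P=f_{P\times Q,l}\,g_{P\times Q,l}$ and apply Cauchy–Schwarz in $Q$. The inner sum in (2.6) is then at most $CA_l\int\mathcal Sf\,\mathcal Sg$, where
$$
\mathcal Sf(x)^2=\sum\sup|f_{R,l}|^21_R(x).
$$
The supremum runs over the sides in those paraproduct coordinates where $f$ is averaged, and the sum runs over the other sides. The function $\mathcal Sg$ is defined in the same way.

The Fefferman–Stein inequality [9] removes the supremum. What remains is a multiparameter dyadic square function. In the shift coordinates it may be composed with the adjoints of the maps
$$
h_I\mapsto h_{I_l},\qquad h_I\mapsto1_{I_l}-1_I .
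$$
By Figiel's theorem [10], these maps have norm $O(\log(2+|l|))$ on every $L^q(\mathbb R)$ with $1<q<\infty$. Hence $\|\mathcal Sf\|_p\lesssim\prod_i\log(2+|l_i|)\|f\|_p$, and similarly for $g$. The sum over $l$ converges. ∎

We apply Proposition 2.5 to $\kappa=F(\langle a\rangle)$, where $a$ takes values in a compact convex set. Then $\kappa_Q$ has the same form, with $a$ replaced by its partial mean over $Q$. For condition (b), put $\rho=|Q\setminus Q'|/|Q|$, and let $u,v$ be the partial means of $a$ over $Q'$ and $Q\setminus Q'$. Then
$$
\kappa_Q-\kappa_{Q'}=G_\rho(\langle u\rangle,\langle v\rangle),\qquad G_\rho(u,v)=F((1-\rho)u+\rho v)-F(u). \tag{2.10}
$$

### 2.3. A lower bound

Let $\mathcal K\subset\mathbb C$ be compact and convex, and let $F$ be smooth near $\mathcal K$. Let $\mathcal N$ be the supremum of $\|T_{F,a}\|_{L^2\to L^2}$ over all $\mathcal K$-valued $a$.

Let $r_{ij}$, for $1\le i\le n$ and $1\le j\le N$, be independent fair signs. Let $\mathbf a$ be a $\mathcal K$-valued function of them. For $\mathbf j=(j_1,\dots,j_n)$, the *past* consists of the signs $r_{il}$ with $l<j_i$, and the *future* of those with $l>j_i$.

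Fix the past and average $\mathbf a$ over the future. The result is a function of the $n$ signs $r_{ij_i}$. Extend it to a function $\alpha_{\mathbf j}:[-1,1]^n\to\mathcal K$ that is affine in each variable. Put
$$
X_{\mathbf j}=\partial_1\cdots\partial_n(F\circ\alpha_{\mathbf j}).
$$

**Proposition 2.6.** *There is $c_0=c_0(n)>0$ with the following property. For each $\mathbf j$, let $E_{\mathbf j}$ be an event, determined by the past of $\mathbf j$, on which*
$$
\sup_{[-1,1]^n}|X_{\mathbf j}-X_{\mathbf j}(0)|\le c_0|X_{\mathbf j}(0)|. \tag{2.11}
$$
*Then*
$$
\sum_{\mathbf j}\mathbb E\big(1_{E_{\mathbf j}}|X_{\mathbf j}(0)|^2\big)\lesssim\mathcal N^2\,\mathbb P\Big(\bigcup_{\mathbf j}E_{\mathbf j}\Big).
$$

*Proof.* Let $r(t)=\operatorname{sgn}\sin2\pi t$ and $\tilde r(t)=\operatorname{sgn}\cos2\pi t$. Let $\lambda$ be a large power of $2$. Realize the signs on $(0,1)^n$ as $r_{ij}(x)=r(\lambda^jx_i)$. This turns $\mathbf a$ into a periodic symbol $a$. Put $\kappa=F(\langle a\rangle)$, and let $f$ be the indicator of $\bigcup E_{\mathbf j}\subset(0,1)^n$.

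Each $E_{\mathbf j}$ is a disjoint union of dyadic rectangles $Q=\prod I_i$, with $|I_i|=\lambda^{1-j_i}/2$, on which the past is constant. For such a rectangle put
$$
g_Q=\otimes_i\, g_i,\qquad g_i(t)=1_{I_i}(t)\,\tilde r(\lambda^{j_i}t).
$$
All these functions $g_Q$ are mutually orthogonal. We claim that
$$
|Q|^{-1}\Lambda_\kappa(f,g_Q)=c^nX_{\mathbf j}(0)+O_n\big(\sup|X_{\mathbf j}-X_{\mathbf j}(0)|\big)+o(1) \tag{2.12}
$$
as $\lambda\to\infty$, uniformly in $Q$, with an absolute real constant $c\ne0$. In the two error estimates that follow, constants may depend on $F$, $\mathcal K$, and $N$.

*Replacing $f$ by $1_Q$.* The function $f-1_Q$ is a sum of indicators of dyadic cubes $\prod K_i\subset(0,1)^n$ of side $\lambda^{-N}/4$. Each has $K_i\cap I_i=\emptyset$ for at least one $i$. In any coordinate,
$$
\sum_{K_i}\|m(1_{K_i},g_i)\|\lesssim|I_i|\log\lambda .
$$
In a coordinate with disjoint supports, divide $I_i$ into periods of length $\lambda^{-j_i}$. The function $g_i$ has mean zero on each period. With the other sides fixed, $\kappa/(x_i-y_i)$ is $O(|x_i-y_i|^{-1})$, and its $x_i$-derivative is $O(|x_i-y_i|^{-2})$. After integration over $y_i\notin I_i$, the $l$th period from the boundary of $I_i$ therefore contributes $O(\lambda^{-j_i}/l)$. The sum over the periods is $O(|I_i|\lambda^{-1}\log\lambda)$. Thus
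$$
\Lambda_\kappa(f-1_Q,g_Q)=O(|Q|\lambda^{-1}\log^n\lambda).
$$

*Averaging out the future.* Averaging over the future is the same as averaging in each $x_i$ over dyadic intervals of length $\lambda^{-j_i-1}$. So for $R=\prod J_i\subset Q$,
$$
\langle a\rangle_R=\alpha_{\mathbf j}(\rho_1,\dots,\rho_n)+O\Big(\sum_i\frac{\lambda^{-j_i-1}}{|J_i|}\Big),\qquad\rho_i=\langle r(\lambda^{j_i}\cdot)\rangle_{J_i}.
$$
The measure $m(1_{I_i},g_i)$ has total variation $O(|I_i|\log\lambda)$. Its restriction to $|J|<\lambda^{-j_i-1/2}$ has total variation $O(|I_i|\lambda^{-1/2})$. Consequently,
$$
|Q|^{-1}\Lambda_\kappa(1_Q,g_Q)=\int F\circ\alpha_{\mathbf j}\,d\nu^{\otimes n}+o(1),
$$
where $\nu$ is the image under $J\mapsto\langle r\rangle_J$ of the measure
$$
\tfrac2\lambda\big(\tilde r(v)-\tilde r(u)\big)1_{J\subset(0,\lambda/2)}\,dJ .
$$

*The main term.* Reflection about $\lambda/4$ shows that $\nu$ has total mass zero. Since $|\langle r\rangle_J|\le\min(1,|J|^{-1})$, the integral $\int|\rho|\,d|\nu|$ is bounded by an absolute constant. By dominated convergence and the Fourier series of $r$ and $\tilde r$,
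$$
\int\rho\,d\nu\longrightarrow\int_0^\infty\!\!\int_0^1\langle r\rangle_{(u,u+t)}\big(\tilde r(u+t)-\tilde r(u)\big)\,du\,\frac{dt}t=-\frac8\pi\sum_{l\ge0}\frac{(-1)^l}{(2l+1)^2}=:c .
$$
Because $\nu$ has mass zero, we may replace $F\circ\alpha_{\mathbf j}$ by its mixed difference at the origin. That difference is
$$
\rho_1\cdots\rho_n\int_{[0,1]^n}X_{\mathbf j}(t_1\rho_1,\dots,t_n\rho_n)\,dt .
$$
This proves (2.12).

Finally take $g=\sum_{\mathbf j}\sum_Q\overline{X_{\mathbf j}(0)}\,g_Q$. Then $\|g\|_2^2$ equals the sum $\Sigma$ to be estimated. For small $c_0$, (2.12) gives $|\Lambda_\kappa(f,g)|\ge\frac12|c|^n\Sigma-o(1)$. On the other hand $|\Lambda_\kappa(f,g)|\le\mathcal N\|f\|_2\Sigma^{1/2}$. Let $\lambda\to\infty$. ∎

## 3. The proof of Theorem 1.1

Replacing $F$ by $F(M\,\cdot)$, we may take $M=1$ in (1.3).

**The upper bound.** By approximation we may assume that $F$ is smooth and that
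$$
\|F\|_{L^\infty(-1,1)}+\|F^{(n)}\|_{L^2(-1,1)}\le1 .
$$
Then $F,\dots,F^{(n-1)}$ are bounded and $\frac12$-Hölder on $[-1,1]$, with constants $O(1)$. Hence the derivatives of $G_\rho$ of order at most $n-1$ are $O(\rho^{1/2})$. By (2.5) and (2.10), conditions (a) and (b) of Proposition 2.5 hold for all proper subsets $S$, with $\delta=1/4$. It remains to verify (a) for the full set.

We begin with a one-dimensional estimate, which is an analogue of the bound for the local time of a bounded martingale. If $w$ is real with $|w|\le1$, and $W'\in L^2(\mathbb R)$, then
$$
\big[\,|DW(\langle w\rangle)|^2\big]\lesssim\varepsilon\log(1/\varepsilon)\,\|W'\|_2^2. \tag{3.1}
$$
To prove it, let $\mathcal M$ be the uncentered Hardy–Littlewood maximal operator. Define $\Psi$ by $\Psi''=(\mathcal MW')^2$ and $\Psi(0)=\Psi'(0)=0$. Then $0\le\Psi\lesssim\|W'\|_2^2$ on $[-1,1]$. Put $u=\langle w\rangle_J$ and $u'=\langle w\rangle_{J'}$. Between $u$ and $u'$ we have $\mathcal MW'\ge|W(u)-W(u')|/|u-u'|$. Therefore
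$$
\Gamma(J)\ge(1-\varepsilon)\big(\Psi(u')-\Psi(u)-\Psi'(u)(u'-u)\big)\ge\tfrac14|W(u)-W(u')|^2 .
$$
Lemma 2.3, applied to $w1_\Omega$, gives (3.1). For $n=1$, the last assertion of Proposition 2.5 now finishes the proof of the upper bound.

Let $n\ge2$. In (2.2), the partitions with fewer than $n$ blocks involve only bounded derivatives of $F$. They are handled by (2.4) and Lemma 2.1(i). The remaining term is at most
$$
\Theta=\int_{[0,1]^n}|F^{(n)}(a^\theta)|\prod_{i=1}^n|a_i^\theta|\,d\theta .
$$
By symmetry, assume that $\varepsilon_1$ is the largest of the $\varepsilon_i$. Write $\theta=(\theta_1,\theta')$, and let $W'=|F^{(n)}|1_{[-1,1]}$. Since $a^\theta$ is affine in $\theta_1$,
$$
\Phi_1:=\Big(\int_0^1|F^{(n)}(a^\theta)|\,|a_1^\theta|\,d\theta_1\Big)^2=\big|W(a^{(1,\theta')})-W(a^{(0,\theta')})\big|^2 .
$$
Fix $\theta'$ and the last $n-1$ sides. By (3.1), $\Phi_1$ has Carleson norm $O(\varepsilon_1\log(1/\varepsilon_1))$ in the first side.

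For $i\ge2$ we have
$$
|a_i^\theta|^2\le\Phi_i:=|a_i^{(0,\theta')}|^2+|a_i^{(1,\theta')}|^2 .
$$
Thus $\Theta\le\int(\Phi_1\cdots\Phi_n)^{1/2}d\theta'$. Apply Lemma 2.1(ii), then Lemma 2.1(i) and (2.4). We obtain
$$
[\Theta^2]\lesssim\varepsilon_1\varepsilon_2^2\cdots\varepsilon_n^2\prod_{i=1}^n\log(1/\varepsilon_i)\lesssim\prod_{i=1}^n\varepsilon_i^{5/4},
$$
because $\varepsilon_1\varepsilon_2^2\le(\varepsilon_1\varepsilon_2)^{3/2}$. This is (a) with $\delta=1/4$.

**The lower bound.** Constant symbols give $\|F\|_{L^\infty(-1,1)}\lesssim\mathcal N_F(1)$.

Suppose first that $F$ is smooth. Put $v_0=3/(4n)$ and $\tau=v_0/L$, where $L$ is a large integer. Let $W^i_j$ be the walk that starts at $0$, has steps $\tau r_{ij}$, and is stopped on reaching $\pm v_0$. Take
$$
\mathbf a=\sum_{i=1}^nW_N^i\in[-\tfrac34,\tfrac34].
$$
Put $u=\sum_iW^i_{j_i-1}$. If $|W^i_{j_i-1}|<v_0$ for all $i$, then
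$$
X_{\mathbf j}(\rho)=\tau^nF^{(n)}\big(u+\tau(\rho_1+\dots+\rho_n)\big).
$$
Let $E_{\mathbf j}$ be the event that this is the case and that $|F^{(n)}(u)|\ge\sqrt\tau$. For small $\tau$, condition (2.11) holds on $E_{\mathbf j}$.

For $|l|<L$, the expected number of visits of each walk to $l\tau$ tends to $L-|l|$ as $N\to\infty$. Apply Proposition 2.6, and let first $N\to\infty$ and then $L\to\infty$. The resulting Riemann sums give
$$
\int_{\mathbb R^n}|F^{(n)}(v_1+\dots+v_n)|^2\prod_{i=1}^n(v_0-|v_i|)_+\,dv\lesssim\mathcal N_F(3/4)^2 .
$$
The $n$-fold convolution of $(v_0-|v|)_+$ is bounded below on $[-\frac12,\frac12]$. Hence
$$
\|F^{(n)}\|_{L^2(-1/2,1/2)}\lesssim\mathcal N_F(3/4).
$$

For continuous $F$, let $\chi$ be a smooth probability density supported in $[-\frac14,\frac14]$. Then $T_{F*\chi,a}=\int\chi(s)T_{F,a-s}\,ds$, so $\mathcal N_{F*\chi}(3/4)\le\mathcal N_F(1)$. Letting $\chi$ tend to the unit mass at $0$ completes the proof of (1.3).

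**The characterization.** It remains to show that if every $T_{F,a}$ is bounded, then $\mathcal N_F(M)<\infty$ for all $M$. Suppose that $\mathcal N_F(M)=\infty$. Choose symbols $a_l$ bounded by $M$ and step functions $f_l,g_l$ with
$$
|\langle T_{F,a_l}f_l,g_l\rangle|>l\,\|f_l\|_p\|g_l\|_{p'} .
$$
After integer translations, we may assume that $f_l$ and $g_l$ are supported in a cube $Q_l$, and that these cubes are disjoint. The $l$th pairing depends only on the symbol in $Q_l$. So $a=\sum_la_l1_{Q_l}$ gives an unbounded operator. ∎

## 4. The proof of Theorem 1.3

The main point is the following estimate. It depends neither on the size of the symbol nor on the dimension of its range. In this section $d\le n$, $\gamma=1-\frac1{2n}$, and $\omega_B$ is as in Lemma 2.4.

**Lemma 4.1.** *Let $a:\mathbb R^d\to\mathbb R^m$ be bounded, and put $V(R)=\int|a-a^\theta(R)|^2\,d\mu_{R,\theta}$. Then for $t>0$,*
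$$
\big[\,|a_i^\theta|^2\,1_{V\le t}\big]_{\{i\}}\lesssim t\,\theta_i^{-1}\,\bar\theta^{-1/(2n)}\,\omega_{\{i\}},
$$
*with a constant depending only on $n$.*

*Proof.* By scaling we may take $t=1$.

First let $m=1$, and fix $\Omega$. For $c\in\mathbb Z$, let $\mathcal F_c$ be the family of rectangles $R\subset\Omega$ with $V(R)\le1$ and $a^\theta(R)\in[c,c+1)$. Let $U_c$ be its union, and put $b=1+(a-c)^2$. On $\mathcal F_c$ we have $b^\theta\le3$, and hence $\langle b\rangle_R\le3/\bar\theta$. Apply Lemma 2.4 with $\phi=(a-c)1_{U_c}$, and then Lemma 2.2 with $s=1-\gamma<1/d$. This gives
$$
\int\mathcal A_{\{i\}}\big(|a_i^\theta|^21_{\mathcal F_c}\big)\lesssim\theta_i^{-1}\omega_{\{i\}}\int_{U_c}b^{1-\gamma}\lesssim\theta_i^{-1}\,\bar\theta^{-1/(2n)}\,\omega_{\{i\}}\,|U_c| .
$$
For $R\in\mathcal F_c$ we have $\mu_{R,\theta}\{|a-c|\le3\}\ge1/2$. So the set $\{|a-c|\le3\}$ has density at least $2^{-d-1}$ in $R$. By (2.1),
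$$
\sum_c|U_c|\lesssim\sum_c|\Omega\cap\{|a-c|\le3\}|\lesssim|\Omega| .
$$
Summing over $c$ proves the scalar case.

For general $m$, let $\xi$ be a standard Gaussian vector in $\mathbb R^m$. Let $V^\xi$ be the variance function of the scalar symbol $\xi\cdot a$, so that $\mathbb EV^\xi=V$. If $V(R)\le1$, then $V^\xi(R)\le4$ with probability at least $3/4$. Also $|\xi\cdot a_i^\theta|\ge|a_i^\theta|/2$ with probability at least $1/2$. Therefore
$$
|a_i^\theta|^21_{V\le1}\le16\,\mathbb E\big(|\xi\cdot a_i^\theta|^21_{V^\xi\le4}\big).
$$
The scalar case and subadditivity finish the proof. ∎

**The upper bound.** Assume $|a_j|\le1$. Put $a=(a_1,\dots,a_k)$, with values in $\mathbb C^k=\mathbb R^{2k}$, and let $F(z)=z_1\cdots z_k$. Fix $S$ with $|S|=d\ge1$ and a rectangle $Q\subset\mathbb R^{S^c}$. We continue to write $a$ for its partial mean over $Q$.

We have $|z|\le e^{-(1-|z|^2)/2}$ for every $z\in\mathbb C$, and $V\le k-|a^\theta|^2$. Each partial derivative of $F$ of order $r\le n$ is either zero or a product of $k-r$ coordinates. Using $\|\cdot\|_{\ell^1}\le\sqrt k\,|\cdot|$, we obtain
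$$
\big|F^{(|\pi|)}(a^\theta)[a_B^\theta:B\in\pi]\big|^2\lesssim e^{-V}\prod_{B\in\pi}k|a_B^\theta|^2\le\prod_{B\in\pi}\Phi_B,\qquad\Phi_B=k|a_B^\theta|^2e^{-V/n}.
$$

For a block $B=\{i\}$, sum Lemma 4.1 over $t=1,2,\dots$ with the weights $e^{-(t-1)/n}$. This gives
$$
[\Phi_{\{i\}}]_{\{i\}}\lesssim k\,\theta_i^{-1}\bar\theta^{-1/(2n)}\omega_{\{i\}} .
$$
For $|B|\ge2$, apply (2.4) to each coordinate of $a$. This gives
$$
[\Phi_B]_B\lesssim k^2\omega_B\le k^{|B|}\omega_B .
$$
By Lemma 2.1(i), for every partition $\pi$,
$$
\Big[\prod_{B\in\pi}\Phi_B\Big]\lesssim k^d\,\bar\theta^{-3/2}\prod_{i=1}^d\varepsilon_i^{1+\frac1{2n}}\log(1/\varepsilon_i).
$$
Since $\bar\theta^{-3/4}$ is integrable, (2.2) yields
$$
\|\kappa_Q\|_\delta\lesssim k^{|S|/2},\qquad\delta=\tfrac1{4n}. \tag{4.1}
$$
This also holds when $S$ is empty, and it proves (a).

For (b) we have $|S|\le n-1$. The partial derivatives of $G_\rho$ of order at most $n-1$ are $O(k\rho)$. By (4.1), (2.5), and (2.10),
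$$
\|\kappa_Q-\kappa_{Q'}\|_\delta\lesssim\min\big(k^{(n-1)/2},\,k^n\rho\big)\le k^{n/2}\rho^\delta .
$$
So Proposition 2.5 applies with $A\approx k^{n/2}$.

**The lower bound.** Let $F(z)=z^k$ and $\tau=(kN)^{-1/2}$. Put
$$
z_j^i=(1+\tau^2)^{-N/2}\prod_{l\le j}(1+\mathrm i\tau r_{il}),\qquad\mathbf a=\prod_{i=1}^nz_N^i .
$$
Then $|\mathbf a|=1$ and $|z_j^i|^{2k}\ge e^{-1}$. Moreover,
$$
X_{\mathbf j}(\rho)=\prod_{i=1}^n\mathrm ik\tau\,(z^i_{j_i-1})^k(1+\mathrm i\tau\rho_i)^{k-1}.
$$
If $N$ is large, (2.11) holds on the whole probability space. Proposition 2.6 gives
$$
\mathcal N^2\gtrsim(Nk^2\tau^2/e)^n=(k/e)^n .
$$
This completes the proof. ∎

## 5. The proof of Theorem 1.4

**The upper bound.** Let $n=2$. We may assume that $k\ge3$ and $\eta\le1/4$. Put $\gamma=1-\eta$ and $\delta=\min(\eta/2,1/16)$. Since $t^k=t_+^k+(-1)^k(-t)_+^k$, it suffices to treat $F(t)=t_+^k$.

Put $b=1+k(1-a)$, so that $1\le b\le3k$. For $r=1,2$ we have $|F^{(r)}(a^\theta)|\lesssim k^re^{-b^\theta/3}$. Also $b_B^\theta=-ka_B^\theta$ for nonempty $B$. Hence the square of the integrand in (2.2) is at most
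$$
C\prod_{B\in\pi}\Phi_B,\qquad\Phi_B=|b_B^\theta|^2e^{-b^\theta/3}.
$$

We claim that in dimension $d\in\{1,2\}$,
$$
[\Phi_B]_B\lesssim\theta_B^{-\gamma}\,\bar\theta^{-1/d}\,k^{1+\eta-1/d}\,\omega_B. \tag{5.1}
$$
Indeed, let $U_t$ be the union of the rectangles $R\subset\Omega$ with $b^\theta(R)\le t$. Apply Lemma 2.4 with $\phi=b1_{U_t}$, and Lemma 2.2 with $s=1+\eta$ and $\alpha=t/\bar\theta$. We obtain
$$
\int\mathcal A_B\big(|b_B^\theta|^21_{b^\theta\le t}1_{R\subset\Omega}\big)\lesssim t^\gamma\theta_B^{-\gamma}\omega_B\,(t/\bar\theta)^{1/d}k^{1+\eta-1/d}|\Omega| .
$$
Summing over $t=1,2,\dots$ with the weights $e^{-(t-1)/3}$ proves (5.1).

The function $\bar\theta^{-(1+\gamma)/2}$ is integrable. So the case $d=1$ of (5.1) gives $\|\kappa_Q\|_\delta\lesssim k^{\eta/2}\le k^{1/8}$ for proper subsets $S$. By (2.5) and (2.10),
$$
\|\kappa_Q-\kappa_{Q'}\|_\delta\lesssim\min(k^{1/8},k^2\rho)\le k^{1/4}\rho^\delta .
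$$

Now let $S=\{1,2\}$. For the partition with one block, (5.1) gives
$$
[\Phi_S]\lesssim\bar\theta^{-1-\gamma}k^{1/2+\eta}\omega_S .
$$
For the partition with two blocks, assume by symmetry that $\theta_1\ge\theta_2$. Apply Lemma 2.1(ii). Estimate $\Phi_{\{1\}}$ by (5.1) with $d=1$, and $\Phi_{\{2\}}$ by (5.1) with $d=2$. This gives
$$
[\Phi_{\{1\}}\Phi_{\{2\}}]\lesssim\theta_1^{-\frac32-\gamma}\theta_2^{-\frac12-\gamma}k^{\frac12+2\eta}\omega_S\le\bar\theta^{-1-\gamma}k^{\frac12+2\eta}\omega_S .
$$
Thus $\|\kappa\|_\delta\lesssim k^{1/4+\eta}$, and Proposition 2.5 applies.

**The lower bound.** Take a binary tree of height $h=\lfloor\sqrt k\rfloor$. Attach to each leaf $\ell$ one extra child $\ell^*$. Number all vertices other than the root in two depth-first orders, in which each vertex precedes its descendants. In the numbering $j_1$, left subtrees come before right subtrees. In the numbering $j_2$, right subtrees come first.

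Put $\zeta_v=r_{1,j_1(v)}\,r_{2,j_2(v)}$, and call $v$ *open* if $\zeta_v=1$. Let $E_\ell$ be the event that the $h$ non-root vertices on the path to $\ell$ are all open. Then
$$
\sum_\ell\mathbb P(E_\ell)=1 .
$$

Let $q_m$ be the probability that a binary tree with $m$ levels contains a fully open path from its top vertex to its bottom level. Then $q_1=1/2$ and $q_{m+1}=q_m-q_m^2/2$. Hence $1/q_{m+1}\ge1/q_m+1/2$, so $q_m\le2/(m+3)$. It follows that
$$
\mathbb P\Big(\bigcup_\ell E_\ell\Big)\le2q_h\le\frac4{\sqrt k},\qquad
P_h:=\prod_{m=1}^h(1-q_m)\ge\frac6{(h+2)(h+3)}\ge\frac1{2k}. \tag{5.2}
$$
The number $P_h$ is the conditional probability, given $E_\ell$, that no other $E_{\ell'}$ occurs.

Let $0<\tau\le1/4$ be a small absolute constant. Define
$$
\mathbf a=
\begin{cases}
1-\dfrac{\tau}{kP_h}\,(1+\zeta_{\ell^*})&\text{if }E_\ell\text{ occurs for exactly one leaf }\ell,\\[2mm]
1&\text{otherwise.}
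\end{cases}
$$
By (5.2), $0\le\mathbf a\le1$.

Fix $\ell$ and put $\mathbf j=(j_1(\ell^*),j_2(\ell^*))$. The vertices on the path to $\ell$ precede $\ell^*$ in both orders. So $E_\ell$ is determined by the past of $\mathbf j$. Every other vertex $v\ne\ell^*$ precedes $\ell^*$ in exactly one order, so one of its two signs lies in the future. Given the past and the two signs of $\ell^*$, these vertices are therefore still open independently with probability $1/2$. Consequently, on $E_\ell$,
$$
\alpha_{\mathbf j}(\rho)=1-\frac\tau k(1+\rho_1\rho_2).
$$
For $F(t)=t^k$ this gives $X_{\mathbf j}=-\tau+O(\tau^2)$, uniformly in $k$. Thus (2.11) holds on $E_\ell$ if $\tau$ is small.

Use the events $E_\ell$ at these indices $\mathbf j$, and the empty event at all others. Proposition 2.6 and (5.2) give $\tau^2\lesssim\mathcal N^2k^{-1/2}$. Hence $\mathcal R_k^{(2)}\gtrsim k^{1/4}$.

For general $n$, take the product of $\lfloor n/2\rfloor$ such symbols in disjoint pairs of variables. The commutator is then a tensor product, with one additional Hilbert transform when $n$ is odd. This gives $\mathcal R_k^{(n)}\gtrsim k^{\lfloor n/2\rfloor/4}$. ∎

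## 6. Applications: Cauchy integrals on polydiscs

### 6.1. Real symbols

*Proof of Corollary 1.2.* Both functions have supremum norm $1$ on $(-M,M)$. For $F(t)=1/(1+\mathrm it)$ we have $|F^{(n)}(t)|=n!\,(1+t^2)^{-(n+1)/2}$. So both $L^2$ norms in (1.3) are comparable to $1$. For $F(t)=e^{\mathrm it}$, both are comparable to $M^{1/2}$. ∎

Theorem 1.1 also gives exact thresholds for non-smooth kernels. For instance, let $F(t)=|t|^s$, where $s>0$ is not an even integer. Then $T_{F,a}$ is bounded on $L^p(\mathbb R^n)$ for all bounded real $a$ if and only if $s>n-\frac12$.

### 6.2. Complex symbols

Theorem 1.3 allows the symbol in Coifman's problem to reach the boundary of the disc of convergence. Let $n\ge2$ and $F(z)=\sum_{k\ge0}c_kz^k$. For every complex $a$ with $\|a\|_\infty\le1$,
$$
\|T_{F,a}\|_{L^p\to L^p}\lesssim\sum_{k\ge0}(1+k)^{n/2}|c_k| .
$$
Indeed, if the right side is finite, the series for $F$ converges uniformly on the closed unit disc. The forms $\Lambda_\kappa$ may then be summed term by term. Testing on monomials shows that any sequence of weights for which this inequality holds is bounded below by a constant multiple of $(1+k)^{n/2}$.
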